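\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newcommand{\ZZ}{\mathbb Z}\newcommand{\QQ}{\mathbb Q}\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}\newcommand{\PP}{\mathbb P}\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}\newcommand{\cS}{\mathcal S}\newcommand{\cD}{\mathcal D}
\newcommand{\M}{\mathcal M}\newcommand{\ev}{\mathrm{ev}}\newcommand{\pt}{\mathrm{pt}}
\newcommand{\vir}[1]{[#1]^{\mathrm{vir}}}\newcommand{\nn}{\mathsf n}\newcommand{\tT}{\mathtt T}
\DeclareMathOperator{\DT}{DT}\DeclareMathOperator{\DR}{DR}\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\NS}{NS}\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\ch}{ch}\DeclareMathOperator{\re}{Re}
\newtheorem{theo}{Theorem}[section]
\newtheorem*{theom}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
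\theoremstyle{remark}
\newtheorem{expl}[theo]{Example}
\numberwithin{equation}{section}

\title{Donaldson--Thomas invariants of abelian threefolds in arbitrary rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14N35; 14F08; 14K05}
\keywords{Donaldson--Thomas invariants, abelian threefolds, multiple cover formula, correlated invariants}

\begin{document}

\begin{abstract}
We give a closed formula for the reduced Donaldson--Thomas invariant of every primitive Chern character of positive discriminant on every complex abelian threefold. This answers a question of Oberdieck, Piyaratne and Toda for these classes. The proof has two steps. We show that deformations and Fourier--Mukai transforms bring any such class with non-zero invariant to rank one. In rank one, we derive the formula conjectured by Bryan, Oberdieck, Pandharipande and Yin from the correlated double ramification cycle formula. As an application, we obtain a numerical criterion for the existence of semistable sheaves of any rank.
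\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Setting, reduced invariants, multiple covers and goal}

Let $A$ be a complex abelian threefold with dual $\widehat A$, and let $v=(r,D,C,s)\in H^{2*}(A,\ZZ)$ be a Chern character.

\subsubsection{Reduced Donaldson--Thomas invariants}
The group $A\times\widehat A$ acts on semistable objects of class $v$ by translation and tensor product. The \emph{reduced Donaldson--Thomas invariant} is a virtual count of the orbits. It was introduced by Gulbrandsen \cite{Gu} and defined for all $v$ by Oberdieck, Piyaratne and Toda \cite{OPT}.

Its behaviour is governed by a quartic form. We identify $H^4(A,\ZZ)$ with $H_2(A,\ZZ)=\wedge^2H_1(A,\ZZ)$. For $\beta$ in this group we set $\Pf(\beta)=\beta^{\wedge3}/6\in\ZZ$ and $\beta^\#=\beta^{\wedge2}/2\in H^2(A,\ZZ)$. The \emph{discriminant} is the polynomial $\Delta$ determined by
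\begin{equation}\label{eq-disc}
r^2\Delta(v)=4\Pf(b)-N^2,\qquad b=\tfrac12D^2-rC,\qquad N=r^2s-rDC+\tfrac13D^3.
\end{equation}
By \cite{OPT}, when $\Delta(v)\geq0$ the invariant depends neither on the polarization nor on the stability condition. We denote it by $\DT(v)$.

\subsubsection{Multiple cover formulas}
The numbers $\DT_{n,\beta}$ attached to $v=(1,0,-\beta,-n)$ count curves up to translation. For $\beta$ of type $(1,1,d)$ they were computed in \cite{BOPY,OS20}. They are equal to $c(4d-n^2)$, where
\begin{equation}\label{eq-c}
\sum_mc(m)q^m=q^{-1}\sum_{j\in\ZZ}q^{j^2}\prod_{j\geq1}(1-q^{4j})^{-6}=q^{-1}+2+8q^3+12q^4+39q^7+56q^8+\cdots.
\end{equation}
For the other types, Bryan, Oberdieck, Pandharipande and Yin conjectured a multiple cover formula \cite[Section 7.6]{BOPY}.

The analogous problem for abelian surfaces is a main application of the correlated invariants of Blomme and Carocci \cite{BC24,BC25a}. They solved it for a large class of insertions in \cite{BC25b}. Oberdieck and Pandharipande \cite{OP} reduced the general case for surfaces to a relative GW/PT correspondence.

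\subsubsection{Towards higher rank}
Much less is known in higher rank. String theory predicts that the coefficients $c(\Delta)$ count states with general charges \cite{MMS,Sen}. Oberdieck, Piyaratne and Toda proved invariance under autoequivalences, and asked for an extension of the conjecture of \cite{BOPY} to arbitrary primitive classes \cite[Section 1.5]{OPT}. Hotchkiss and Perry \cite{HP} proved non-vanishing for particular classes of higher rank, which gave the period-index conjecture for abelian threefolds.

The goal of this paper is to find this extension and prove it, for all primitive classes with $\Delta>0$.

\subsection{Strategy}

\emph{Rank one.} We pass to Gromov--Witten theory with Pardon's theorem \cite{Pa} and degenerate $A$ to a cycle of $\PP^1$-bundles over an abelian surface $S$. Curve classes of different types then become components of a single space of rubber maps to $S\times\PP^1$, distinguished by their correlator. This way of comparing classes goes back to \cite{Bl25,BC25b}; see also \cite{BCK}.

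We then evaluate the correlated DR formula of \cite{BC25a} at a character. All its tropical correction terms cancel, and what remains is an ordinary DR cycle on a cyclic cover of $S$. This gives a linear recursion which determines every type from the types $(1,1,d)$.

\emph{Higher rank.} The autoequivalences of a fixed $A$ are in general too few to reach rank one. Following an idea of \cite{HP}, we also move $A$ inside the Hodge locus of $v$. We show that all integral classes in an open cone of $H^2(A,\RR)$ become line bundles somewhere on this locus. A suitable twist, followed by the Fourier--Mukai transform, makes $v$ a polynomial in a single polarization. We can then specialize to a product of elliptic curves, where Bhargava's reduction of cubes \cite{Bh} applies. The purely arithmetic reduction theory of these classes is due to Krutelevich \cite{Kr}. The issue here is to realize a reduction by geometric operations.

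\subsection{Sections content and results}

\subsubsection{Curve classes}
Section \ref{sec-reduced} collects the properties of reduced invariants that we need. Section \ref{sec-GW} relates them to Gromov--Witten invariants of families, and Section \ref{sec-DR} evaluates the correlated DR cycle at a character. These results are combined in Section \ref{sec-rank-one}.

We call a curve class \emph{positive} if it is a positive multiple of the square of an ample class. It then has a type $(d_1,d_2,d_3)$ with $d_1|d_2|d_3$. We set $\nn(\beta,k)=\sum\delta^2$, where the sum is over the $\delta\geq1$ such that
\begin{equation}\label{eq-n}
\delta\,|\,k,\qquad\delta\,|\,\beta,\qquad k\delta\,|\,\beta^\#,\qquad k^2\delta\,|\Pf(\beta).
\end{equation}

\begin{theom}\textbf{\ref{theo-rank-one}.}
For every positive class $\beta$ and every $n\in\ZZ$,
\[\DT_{n,\beta}=\sum_{k|n}(-1)^{n-n/k}\,\frac{\nn(\beta,k)}k\;c\Big(\frac{4\Pf(\beta)-n^2}{k^2}\Big).\]
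\end{theom}

\subsubsection{The formula in arbitrary rank}
To state the main result, proved in Section \ref{sec-higher}, we need three definitions.
\begin{itemize}
\item The class $v$ is \emph{positive} if $v=\re(\lambda e^{B+i\omega})$ with $\lambda\in\CC^*$, $B,\omega\in\NS(A)_\RR$ and $\omega$ ample. For $r>0$, this means that $b$ is positive and $\Delta(v)>0$.
\item A class in $H^{2*}(A,\RR)$ is \emph{pure} if it is a limit of classes $\lambda e^B$ with $\lambda\in\RR$ and $B\in H^2(A,\RR)$.
\item The cubic covariant $v^\flat$ is defined by $\chi(v^\flat,-)=\frac12\,\mathrm d_v\Delta$, where $\chi$ is the Euler pairing.
\end{itemize}
Let $\cD(v)$ be the set of pairs of positive integers $(k,\delta)$ such that $\delta|k$, the class $v$ is congruent modulo $\delta$ to an integral pure class, and for some $j\in k\ZZ$
\[v^\flat\equiv jv\pmod{2k\delta},\qquad\Delta(v)+j^2\equiv0\pmod{4k^2\delta}.\]

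\begin{theom}\textbf{\ref{theo-main}.}
Let $v$ be a primitive Chern character on an abelian threefold, with $\Delta=\Delta(v)>0$. If $v$ is not positive, then $\DT(v)=0$. If $v$ is positive, then
\[\DT(v)=\sum_{(k,\delta)\in\cD(v)}(-1)^{\Delta-\Delta/k^2}\,\frac{\delta^2}k\;c\Big(\frac\Delta{k^2}\Big).\]
In particular, $\DT(v)=c(\Delta)$ when $v$ is positive and $v^\flat$ is primitive.
\end{theom}

The theorem leaves open the invariants of imprimitive classes, and those of higher rank classes with $\Delta\leq0$, where wall-crossing can occur.

\subsubsection{Existence of semistable objects}
In Section \ref{sec-explicit} we show that the sum above is positive. This has a consequence for classes of any divisibility. We write $\Stab^\circ(A)$ for the main component of the space of stability conditions.

\begin{theom}\textbf{\ref{theo-existence}.}
Every positive Chern character is the class of a $\sigma$-semistable object, for every $\sigma\in\Stab^\circ(A)$. If $r>0$, $b$ is positive and $N^2<4\Pf(b)$, then $v$ is the class of a Gieseker semistable sheaf for every polarization.
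\end{theom}

\section{About Chern characters and reduced invariants}\label{sec-reduced}

\subsection{Positive classes}

For $D\in H^2(A,\ZZ)$ we set $\Pf(D)=D^3/6$. In a diagonalizing basis one checks that
\begin{equation}\label{eq-adj}
(D^2/2)^\#=\Pf(D)D,\quad(b^\#)^2/2=\Pf(b)\,b,\quad b\cdot b^\#=3\Pf(b),\quad\Pf(b^\#)=\Pf(b)^2.
\end{equation}
For $r\neq0$ we have $ve^{-D/r}=(r,0,-b/r,N/r^2)$. The polynomial $\Delta$ is the quartic invariant of the spin group \cite[Appendix A]{OPT}, so it is preserved by parallel transport and by derived equivalences.

Let $\Phi\colon D^b(A)\to D^b(\widehat A)$ be the Fourier--Mukai transform. Up to signs and Poincar\'e duality, it reverses the order of the components of $v$. It sends $e^Z$ to a multiple of $e^{-Z^{-1}}$. Thus shifts, twists by line bundles and $\Phi$ preserve positivity. These operations bring any non-zero Chern character to positive rank, because $\int ve^{H}$ cannot vanish for all ample $H$.

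\begin{lem}\label{lem-positive}
Assume $r>0$. Then $v$ is positive if and only if $b$ is positive and $\Delta(v)>0$. In that case, $A\times\widehat A$ acts with finite stabilizers on objects of class $v$.
\end{lem}

\begin{proof}
After multiplying by $e^{-D/r}$, we may assume $D=0$. If $v=\re(\lambda e^{Z})$, then $\re(\lambda Z)=0$, so $Z=z\omega$ with $z\notin\RR$. Hence $C=-r|z|^2\omega^2/2$ and $b$ is positive.

Suppose now that $b$ is positive. Then $v=(r,0,-m_2\omega^2/2,m_3\omega^3/6)$ with $\omega$ ample and $m_2>0$. The sequence $r,0,-m_2,m_3$ satisfies the linear recurrence with characteristic polynomial $z^2+(m_3/m_2)z+m_2/r$. It has the form $\re(\lambda z^j)$ with $z\notin\RR$ exactly when $4m_2^3>rm_3^2$, that is, when $\Delta(v)>0$.

Finally, a class $(x,\xi)\in H_1(A)\oplus H^1(A)$ in the homology of a connected stabilizer satisfies $\iota_xv+\xi\wedge v=0$. With $D=0$, the degree one part gives $\xi=0$. The degree three part gives $\iota_xb=0$, so $x=0$.
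\end{proof}

\subsection{Known properties}

We use the following results.
\begin{enumerate}
\item[(R1)] \cite[Theorem 1.1, Proposition 1.2, Section 1.6]{OPT} The stability conditions of \cite{BMS} satisfy the support property for the full lattice of Chern characters, and they lie in $\Stab^\circ(A)$. If $\Delta(v)\geq0$, the invariants $\DT_\sigma(v)$, $\sigma\in\Stab^\circ(A)$, and the Gieseker invariants $\DT_H(v)$ are all equal. They are preserved by autoequivalences.
\item[(R2)] \cite[Theorem 1.1]{Pi} Up to shift and rescaling, $\Phi$ sends some of these stability conditions to ones of the same kind on $\widehat A$. With (R1), it therefore identifies the main components, and $\DT(\Phi v)=\DT(v)$ when $\Delta(v)\geq0$.
\item[(R3)] \cite[Section 1.3, Theorem 14.4]{HP} Let $\cA$ be a projective abelian scheme of relative dimension three over a smooth variety. Let $M$ be an open subspace of the relative moduli space of simple objects without negative self-extensions. Assume that $M$ is proper over the base and preserved by $\cA\times\widehat\cA$, with finite stabilizers. Then $M/(\cA\times\widehat\cA)$ has a symmetric perfect obstruction theory over the base. On a fibre, its class in K-theory is that of $R\mathrm{Hom}(E,E)[1]$ up to trivial bundles. The degree of the virtual class is locally constant on the base. For moduli of stable objects, it is the reduced invariant.
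\item[(R4)] \cite{OS18,OS20} For positive $\beta$, the number $\DT_{n,\beta}$ is also the invariant of $P_n(A,\beta)/A$, where $P_n(A,\beta)$ is the moduli space of stable pairs. It equals $c(4d-n^2)$ for $\beta$ of type $(1,1,d)$.
\end{enumerate}
Pairs $(A,\beta)$ with $\beta$ positive of given type form a connected family, polarized by $\beta^\#$. By (R3), the series
\[Z_\beta(y)=\sum_n\DT_{n,\beta}\,y^n\]
only depends on the type of $\beta$. We therefore use this notation for any non-degenerate element $\beta$ of the second exterior power of a lattice of rank six.

\subsection{Deformation invariance}

In higher rank, a relative polarization may leave strictly semistable objects on special fibres. As in \cite{HP}, we remove them by perturbing a relative stability condition.

\begin{prop}\label{prop-defo}
Let $\cA\to U$ be a polarized abelian scheme of relative dimension three over a connected variety. Let $v$ be a flat family of primitive positive Chern characters of rank $r>0$. Then $\DT(v_t)$ does not depend on $t\in U$.
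\end{prop}

\begin{proof}
We may assume that $U$ is a smooth connected curve. Fix an isomorphism between $\CC$ and an algebraic closure of $\CC(U)$, so that the geometric generic fibre $A_\eta$ is a complex abelian threefold. It is enough to prove $\DT(v_t)=\DT(v_\eta)$ for each closed point $t$.

Let $R$ be the henselian local ring at $t$, and let $K$ be the lattice of Chern characters on $A_t$. Specialization embeds the corresponding lattice of $A_\eta$ in $K$. By \cite[Theorem 1.3]{BLMNPS}, the construction of \cite{BMS} gives a stability condition $\sigma$ over $R$.

By (R1), $\sigma_t$ satisfies the support property for some quadratic form on $K_\RR$. After a finite extension of $R$, any semistable object on $A_\eta$ specializes to a semistable object on $A_t$ \cite[Theorem 21.24]{BLMNPS}. So the same quadratic form works on $A_\eta$, and $\sigma$ is a stability condition over $R$ with respect to $K$.

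By the deformation theorem \cite[Theorem 1.2]{BLMNPS}, we may perturb its central charge in $\mathrm{Hom}(K,\CC)$. Walls are locally finite and $v$ is primitive. Hence there is a small rational perturbation $\sigma'$ with no strictly semistable object of class $v$ on either fibre. On both fibres, $\sigma'$ lies in the main component.

The space $M_{\sigma'}(v)$ is proper over $R$ \cite[Theorem 21.24]{BLMNPS}. It is an open subspace of the moduli space of simple objects, invariant under $\cA\times\widehat\cA$, and stabilizers are finite by Lemma \ref{lem-positive}. These properties spread out to an \'etale neighbourhood of $t$. We conclude with (R3) and (R1).
\end{proof}

\section{Gromov--Witten invariants of transverse families}\label{sec-GW}

Write $A=V/H_1(A,\ZZ)$. A class $\beta\in\wedge^2H_1(A,\ZZ)$ is a Hodge class if and only if its image in $\wedge^2_\CC V$ vanishes. Let $\cA\to B$ be a projective deformation of $A=\cA_0$ over a smooth variety of dimension three. Near $0$, the image of $\beta$ is a holomorphic section of a bundle of rank three. We call the family \emph{transverse} if this section has a simple zero at $0$.

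In a transverse family, the curves of class $\beta$ on $A$ form an open, closed and compact part of the relative moduli spaces. All integrals below are taken over this part. For $\gamma\in H^4(A,\QQ)$, we define the connected genus $h$ invariant
\[I_h(\beta)=\int_{\vir{\M_{h,2}(\cA/B,\beta)}}\ev_1^*\pt\cdot\ev_2^*\gamma .\]

\begin{prop}\label{prop-GWDT}
For positive $\beta$, the series $Z_\beta(y)$ is the expansion of a rational function. For any transverse family,
\[\sum_hI_h(\beta)u^{2h-2}=\langle\gamma,\beta\wedge\beta\rangle\,Z_\beta(-e^{iu}).\]
\end{prop}

\begin{proof}
Pardon's theorem \cite[Theorem 1.7]{Pa} applies to families of threefolds with trivial canonical class, with insertions given by compactly supported classes on the relative space of cycles. It says that the stable pairs series is a rational function of $y$, and that it equals the disconnected Gromov--Witten series at $y=-e^{iu}$. We apply it to the insertions $\tau_0(\pt)\tau_0(\gamma)$ and identify both sides. Rationality of $Z_\beta$ follows by choosing $\gamma$ with $\langle\gamma,\beta\wedge\beta\rangle\neq0$. (Every type occurs in a transverse family, see Section \ref{sec-degeneration}.)

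\emph{Stable maps.} Consider a connected component of the source which does not carry the point insertion. Using the divisor equation if needed, it carries exactly one insertion, of real degree at most $4$. By translation, its moduli space with one marking splits off a factor $\cA$, compatibly with the virtual class. The insertion integrates to zero along this factor. So only connected curves contribute.

\emph{Stable pairs.} Let $P=P_n(A,\beta)$. The Chern character of a family of complexes over an Artinian base is horizontal and remains in the Hodge filtration \cite{Bl72}. By transversality, the relative moduli space is therefore equal to $P$ as a scheme.

Let $p\colon P\to P/A$ be the quotient map, and let $I$ be the universal complex. Siebert's formula \cite{Si} expresses a virtual class through the Fulton class $c_F$ and the K-theory class of the obstruction theory, and it is compatible with smooth pull-back. By (R3), both the virtual class of the family and $p^*\vir{P/A}$ are the three-dimensional part of $c(R\mathrm{Hom}(I,I))\cap c_F(P)$. So they are equal.

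It remains to integrate $\tau_0(\pt)\tau_0(\gamma)$ over the family of translates of one cycle $\Sigma$ of class $\beta$. The result is the integral of $\gamma$ under the difference map $\Sigma\times\Sigma\to A$, which is $\langle\gamma,\beta\wedge\beta\rangle$.
\end{proof}

\section{The correlated DR cycle evaluated at a character}\label{sec-DR}

\subsection{Setting}

Let $S$ be an abelian surface, $\Lambda=H_1(S,\ZZ)$, and let $\alpha\in\wedge^2\Lambda$ be an ample curve class. We assume that $S$ has a polarization $H$ which is not proportional to $\alpha$. Any type of $\alpha$ can be realized in this way on a product of elliptic curves. We can then choose a family $\cS\to U$ of $H$-polarized surfaces over a smooth curve, with $S=\cS_{t_0}$, in which $\alpha$ does not remain a Hodge class to first order. Virtual classes in this section are those of the family, near $t_0$.

Let $a=(a_i)$ be integers with sum zero. Let $R_h(a)$ be the space of connected genus $h$ rubber maps to $\cS\times\PP^1$, of class $\alpha$, with contact orders $a_i$ at points $p_i$ and possibly with interior markings. If $m$ divides every $a_i$, the \emph{correlator of level $m$} of \cite{BC24} is the locally constant function
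\[\sum_i\frac{a_i}mf(p_i)\in S[m]=\Lambda/m\Lambda.\]
We write $R_h^\theta(a)$ for the part where it equals $\theta$.

Let $\chi\colon\Lambda\to\CC^*$ be a character of order $m$, with kernel $\Lambda_\chi$. It defines a cyclic cover $\pi\colon S_\chi\to S$, which extends to the family near $t_0$. If $\alpha\in\wedge^2\Lambda_\chi$, let $R'_h$ be the space of rubber maps for $\cS_\chi$ in the class $\alpha$. Otherwise $R'_h$ is empty.

\subsection{The formula of Blomme and Carocci}

We recall the main theorem of \cite[Section 6.2]{BC25a}. The strata of the space of stable maps to $S$ are indexed by triples $(\Gamma,\widetilde K,\varphi)$. Here $\Gamma$ is the dual graph, decorated by curve classes. The group $\widetilde K\subset\Pic^0(S)[m]$ consists of the bundles whose pull-back is trivial on each component of the curve. The pairing $\varphi\colon\widetilde K\otimes H_1(\Gamma,\ZZ/m)\to\mu_m$ gives their holonomy.

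The cycle $\sum_\theta\DR^\theta_{h,a}\cdot(\theta)$, with values in the group algebra of $S[m]$, is the degree $h$ part of $\Psi\cdot\mathfrak F$. The factor $\Psi$ is an exponential in the $\psi$-classes of the markings. The factor $\mathfrak F$ is piecewise polynomial, and on the cone of $(\Gamma,\widetilde K,\varphi)$ it equals
\begin{equation}\label{eq-BC}
m^{2h-b_1(\Gamma)}\sum_{\tT\in H_1(\Gamma,\ZZ/m)}\mathfrak C_{\Gamma,\tT}\cdot\mathrm{Av}\big(\varphi(-,\tT)\big).
\end{equation}
The last factor is the average of the elements of $S[m]$ whose Weil pairing with $\widetilde K$ is $\varphi(-,\tT)$. The term $\mathfrak C_{\Gamma,\tT}$ is a power series in the edge lengths, depending only on the underlying graph, $\tT$ and $a/m$. We only need to know that $\Psi$ and the $\mathfrak C_{\Gamma,0}$ are the terms of Pixton's formula \cite{JPPZ} for the weights $a/m$.

The formula is obtained in \cite{BC25a} by capping an operational class with the virtual class. It therefore holds equally for the virtual class of the family $\cS\to U$.

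\subsection{Cancellation of the tropical terms}

\begin{prop}\label{prop-character}
For any cohomology class $\eta$ on the product of copies of $S$ indexed by the markings,
\[\sum_{\theta\in S[m]}\chi(\theta)\int_{\vir{R^\theta_h(a)}}\ev^*\eta=m^{2h-1}\int_{\vir{R'_h(a/m)}}\ev^*\pi^*\eta .\]
\end{prop}

\begin{proof}
The character $\chi$ is the Weil pairing with a line bundle $L_\chi$ of order $m$, which becomes trivial on $S_\chi$. Apply $\chi$ to \eqref{eq-BC}. The average is sent to $0$ if $L_\chi\notin\widetilde K$, and to $\varphi(L_\chi,\tT)$ otherwise.

For $\phi\in H^1(\Gamma,\mu_m)$, let $\M_{\Gamma,\phi}$ be the open and closed part of the stratum of $\Gamma$ where $L_\chi$ is trivial on each component and has holonomy $\phi$. The passage from piecewise polynomials to decorated strata is linear \cite[Section 6]{HMPPS}. Let $\mathfrak c_{\Gamma,\tT}$ be the polynomial in $\psi$-classes attached to $\Psi\,\mathfrak C_{\Gamma,\tT}$ in this way, in the appropriate degree. The left-hand side of the proposition is then
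\begin{equation}\label{eq-graphsum}
\sum_\Gamma\frac{m^{2h-b_1(\Gamma)}}{|\mathrm{Aut}\,\Gamma|}\sum_{\tT}\sum_\phi\phi(\tT)\int_{\vir{\M_{\Gamma,\phi}}}\mathfrak c_{\Gamma,\tT}\cdot\ev^*\eta .
\end{equation}

We claim that the integral does not depend on $\phi$. On $\M_{\Gamma,\phi}$, each component of the curve has $m$ lifts to $S_\chi$. Once lifts are chosen, the two branches at each node differ by a deck transformation, and these form a cochain representing $\phi$. So the choices of lifts form an \'etale cover of $\M_{\Gamma,\phi}$ of degree $m^{|V(\Gamma)|}$. This cover is a disjoint union of $m^{|V(\Gamma)|-1}$ spaces, one for each cochain. Each is obtained from the vertex spaces of $\cS_\chi$ by gluing along graphs of deck transformations, the twisted diagonals of \cite[Section 4.4]{BC25a}.

Deck transformations are translations, so their graphs are homologous to the diagonal. The integrand is pulled back from the vertex spaces. Hence the integral equals $\frac1m$ times the integral of $\mathfrak c_{\Gamma,\tT}\cdot\ev^*\pi^*\eta$ over the ordinary stratum of $\Gamma$ for $\cS_\chi$. This proves the claim.

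Now $\sum_\phi\phi(\tT)$ equals $m^{b_1(\Gamma)}$ if $\tT=0$, and vanishes otherwise. What remains of \eqref{eq-graphsum} is $m^{2h-1}$ times Pixton's formula for $\cS_\chi$ with weights $a/m$.
\end{proof}

\section{The formula in rank one}\label{sec-rank-one}

We keep the notation of Section \ref{sec-DR} and fix $d\geq1$. For $x\in\Lambda$, set
\[\beta_x=\alpha+e\wedge(x+de')\in\wedge^2(\Lambda\oplus\ZZ e\oplus\ZZ e').\]
Its type only depends on $x$ modulo $d\Lambda$, and $\Pf(\beta_x)=d\Pf(\alpha)$.

\subsection{Degeneration}\label{sec-degeneration}

\subsubsection{The family}
Let $\Pi$ be the space of triples $(t,g,L)$ with $t\in U$, $g\in\cS_t$ and $L\in\Pic^0(\cS_t)$. We work near the point $p_0=(t_0,g_0,\cO)$, where $g_0=-x/d\in S[d]$.

To $p\in\Pi$ we attach a cycle $Y_p$ made of an even number of copies of $\PP(\cO\oplus L)$. They are glued along their zero and infinity sections, and one of the gluings is shifted by $g$. The cycle $Y_p$ is a limit, as $q\to0$, of complex tori $X_{p,q}$. Each of them is the quotient of the $\CC^*$-extension of $\cS_t$ defined by $L$ by a lift of $g$.

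Explicitly, write $\cS_t=V_t/\Lambda$ and represent $L$ by an antilinear form $\ell$ on $V_t$. Then $X_{p,q}$ is the quotient of $V_t\oplus\CC$ by the vectors $(\lambda,\ell(\lambda))$ for $\lambda\in\Lambda$, together with $e=(0,1)$ and $e'=(g,\tau)$, where $\tau$ is a multiple of $\log q$. Compute the image of $\beta_x$ in $\wedge^2_\CC(V_t\oplus\CC)$. One finds that near $p_0$ the Hodge locus of $\beta_x$ is the smooth surface
\[\mathcal Z=\{t=t_0,\ d(g-g_0)=\varphi_\alpha(L)\}\subset\Pi,\]
cut out transversally and independent of $q$. Here $\varphi_\alpha\colon\widehat S\to S$ is the isogeny induced by $\alpha$, with the appropriate sign. At $p_0$ the class $\beta_x$ is positive.

Replace $H$ by a large multiple divisible by $d$. Then the threefold $B=\{L=\varphi_H(g)\}$ contains $p_0$ and meets $\mathcal Z$ transversally there. Over $B$, the tori are polarized. Together with the $Y_p$ they form Mumford's projective semistable degeneration of torus rank one \cite{Mu}, \cite[Chapter VI]{FC}. For $q\neq0$ we obtain a transverse family for $\beta_x$.

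Let $\gamma$ be the pull-back of the point class of $S/\langle g_0\rangle$, divided by the order of $g_0$. It extends over the degeneration. It restricts to the pull-back of the point class of $S$ on each component of $Y_{p_0}$, and
\begin{equation}\label{eq-gamma}
\langle\gamma,\beta_x\wedge\beta_x\rangle=2\Pf(\alpha).
\end{equation}

\subsubsection{The graph sum}
For $w,\kappa\in\ZZ_{>0}^\nu$, let $R_h(w)$ be the rubber space with two interior markings and with contact orders $w_i$ and $-w_i$ at points $p_i$ and $p'_i$. Let $\xi\colon R_h(w)\to S^\nu$ have coordinates $f(p_i)-f(p'_i)$. Let $\omega_\kappa$ be Poincar\'e dual to the push-forward of $[S]$ under $g\mapsto(\kappa_1g,\dots,\kappa_\nu g)$. We set
\[\eta_\kappa=\ev_1^*\pt\cdot\ev_2^*\pt\cdot\xi^*\omega_\kappa .\]

\begin{prop}\label{prop-degeneration}
We have
\[I_h(\beta_x)=\sum_{\nu\geq1}\frac1{\nu!}\sum_{w\cdot\kappa=d}w_1\cdots w_\nu\Big(\frac\rho d\Big)^4\int_{\vir{R^\theta_{h-\nu}(w)}}\eta_\kappa,\]
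where $\rho=\gcd(w)$, the correlator has level $\rho$, and $\theta=(d/\rho)g_0$.
\end{prop}

\begin{proof}
We apply the degeneration formula \cite{Li} over $B$, with the point insertion specialized to the first component of the cycle. The classes with the same limit as $\beta_x$ are the $\beta_{x+y}$, $y\in\Lambda$. For $y\neq0$, their Hodge loci avoid a neighbourhood of $p_0$. So $I_h(\beta_x)$ is a sum of local contributions at $p_0$ of glued spaces of relative maps.

\emph{Changing the slice.} These glued spaces are defined over all of $\Pi$. Apply Abel's theorem to each component of the curve and add the resulting relations. This shows that, near $p_0$, the glued spaces lie over $\mathcal Z$. Thus their virtual classes, capped with the insertions, push forward to multiples of $[\mathcal Z]$. The local contribution is this multiple, and any slice transverse to $\mathcal Z$ computes it. We may therefore replace $B$ by the slice $\{L=\cO\}$, where every component is $\cS\times\PP^1$.

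\emph{The graphs.} The gluing conditions and the insertion $\gamma$ only involve the projection to $\cS$. Suppose a vertex is not an unmarked trivial cylinder. Its space of relative maps then maps to a rubber space, with virtual relative dimension one. The push-forward of the virtual class is zero, while its cap product with a point of $\PP^1$ pushes forward to the rubber class \cite[Lemma 2]{MP}.

So there is one main vertex, which carries both markings, and all other vertices are trivial cylinders. These form $\nu$ chains attached to the main vertex at both ends, and the main vertex has genus $h-\nu$. The $i$-th chain has weight $w_i$ and winds $\kappa_i$ times around the cycle, so $w\cdot\kappa=d$. Each node contributes $w_i$ and each cylinder $1/w_i$, for a total of $w_i$ per chain. With a suitable orientation, the gluing condition is $\xi_i=\kappa_ig$ for all $i$.

\emph{The contribution of $g_0$.} On $R^\theta_{h-\nu}(w)$, the map $\xi$ takes values in
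\[W_\theta=\Big\{\sum_i\frac{w_i}\rho\,\xi_i=\theta\Big\}\subset S^\nu,\]
a translate of a connected abelian subvariety of codimension two. The map $g\mapsto(\kappa_ig)$ meets $W_\theta$ transversally, at the $(d/\rho)^4$ solutions of $(d/\rho)g=\theta$. Hence only $\theta=(d/\rho)g_0$ contributes at $g_0$. Its contribution is given by the point class of $W_\theta$, which is $(\rho/d)^4\,\omega_\kappa|_{W_\theta}$.
\end{proof}

\subsection{The recursion}

Let $\chi$ be a character of $\Lambda/d\Lambda$, of order $m$. If $\alpha\in\wedge^2\Lambda_\chi$, we denote by $\beta'_{x'}$, $x'\in\Lambda_\chi$, the classes built in the same way from $(\Lambda_\chi,\alpha,d/m)$. Their Pfaffian is $\Pf(\beta_x)/m^2$. If $\alpha\notin\wedge^2\Lambda_\chi$, sums over $x'$ are understood to be zero. From now on we view $Z_\beta$ as a series in $u$, through $y=-e^{iu}$.

\begin{prop}\label{prop-recursion}
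We have
\begin{equation}\label{eq-recursion}
\sum_{x\in\Lambda/d\Lambda}\chi(x)\,Z_{\beta_x}(u)=m\sum_{x'\in\Lambda_\chi/\frac dm\Lambda_\chi}Z_{\beta'_{x'}}(mu).
\end{equation}
\end{prop}

\begin{proof}
Multiply Proposition \ref{prop-degeneration} by $\chi(x)$ and sum over $x$. The map $g_0\mapsto(d/\rho)g_0$ from $S[d]$ onto $S[\rho]$ has kernel of order $(d/\rho)^4$. The character $\chi$ is trivial on this kernel exactly when $m|\rho$. Replacing $\chi$ by $\chi^{-1}$ does not change $\Lambda_\chi$, so Proposition \ref{prop-character} gives
\[\sum_x\chi(x)I_h(\beta_x)=\sum_\nu\frac1{\nu!}\sum_{\substack{w\cdot\kappa=d\\ m|w}}w_1\cdots w_\nu\;m^{2(h-\nu)-1}\int_{\vir{R'_{h-\nu}(w/m)}}\pi^*\eta_\kappa .\]
Denote by primes the corresponding classes for $S_\chi$. We have $\pi^*\pt=m\,\pt'$. Also $\pi_*\omega'_\kappa=m\,\omega_\kappa$, so that $\pi^*\omega_\kappa=m^{\nu-1}\omega'_\kappa$. Writing $w=mw'$, the total power of $m$ is
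\[\nu+(2h-2\nu-1)+2+(\nu-1)=2h.\]
Compare with the same identity for $S_\chi$, the degree $d/m$ and the trivial character. We get
\[\sum_x\chi(x)I_h(\beta_x)=m^{2h}\sum_{x'}I_h(\beta'_{x'}).\]
The Pfaffian of $\alpha$ in $\Lambda_\chi$ is $\Pf(\alpha)/m$. So the result follows from Proposition \ref{prop-GWDT} and \eqref{eq-gamma}.
\end{proof}

\subsection{Solving the recursion}

\begin{lem}\label{lem-n}
For every $k\geq1$,
\[\sum_x\chi(x)\,\nn(\beta_x,k)=m^2\sum_{x'}\nn(\beta'_{x'},k/m),\]
where the right-hand side is zero if $m\nmid k$.
\end{lem}

\begin{proof}
Write $\alpha=s_1e_1\wedge e_2+s_2e_3\wedge e_4$ with $s_1|s_2$. The divisibilities of $\beta_x$ and $\beta_x^\#$ are $\gcd(s_1,x,d)$ and $\gcd(s_1s_2,\alpha\wedge x,ds_1)$. Set
\[\mu=\gcd(k,s_1,s_1s_2/k)=\gcd(k,s_1)\gcd(k,s_2)/k\in\QQ.\]
The conditions \eqref{eq-n} on $\delta$ split into two groups:
\begin{enumerate}
\item[(i)] $\mu/\delta$ and $d\mu/k\delta$ are integers;
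\item[(ii)] $x$ lies in the lattice $\Lambda_\delta=\{x:\ \delta|x,\ k\delta|\alpha\wedge x\}$.
\end{enumerate}
Put $\epsilon=\mu/\delta$ and $l=k/\epsilon$. In terms of $(\epsilon,l)$, the integers $\delta$ satisfying (i) correspond to the factorizations $k=\epsilon l$ such that $l|d$, $\epsilon|\alpha$ and $l|\Pf(\alpha/\epsilon)$.

The lattice $\Lambda_\delta$ is defined by $\gcd(l,s_1/\epsilon)\,|\,x_1,x_2$ and $\gcd(l,s_2/\epsilon)\,|\,x_3,x_4$. It contains $d\Lambda$ and has index $(\delta l)^2$. The character $\chi$ is trivial on it if and only if $m|l$ and the contraction of $\alpha/\epsilon$ with $\chi\in\mathrm{Hom}(\Lambda,\QQ/\ZZ)$ vanishes. In a basis adapted to $\Lambda_\chi$, one sees that the last condition means $\alpha/\epsilon\in\wedge^2\Lambda_\chi$. Therefore
\[\sum_x\chi(x)\,\nn(\beta_x,k)=d^4\sum l^{-2},\]
summed over the factorizations $k=\epsilon l$ with $m|l|d$, $\alpha/\epsilon\in\wedge^2\Lambda_\chi$ and $l|\Pf(\alpha/\epsilon)$.

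Now apply this formula to $(\Lambda_\chi,d/m,k/m)$ and the trivial character. The same $\epsilon$ occur, with $l$ replaced by $l/m$. Each term $d^4l^{-2}$ is thus divided by $m^2$.
\end{proof}

\begin{theo}\label{theo-rank-one}
For every positive class $\beta$ and every $n\in\ZZ$,
\[\DT_{n,\beta}=\sum_{k|n}(-1)^{n-n/k}\,\frac{\nn(\beta,k)}k\;c\Big(\frac{4\Pf(\beta)-n^2}{k^2}\Big).\]
\end{theo}

\begin{proof}
By (R4) and the rationality of $Z_\beta$, it suffices to prove the vanishing of
\[F_\beta(u)=Z_\beta(u)-\sum_k\frac{\nn(\beta,k)}k\,Z_{(1,1,\Pf(\beta)/k^2)}(ku).\]
This series vanishes for the types $(1,1,d)$. By Proposition \ref{prop-recursion} and Lemma \ref{lem-n}, it satisfies \eqref{eq-recursion}.

We use induction on the Pfaffian. For $\chi\neq1$, the right-hand side of \eqref{eq-recursion} for $F$ vanishes by induction. Hence $F_{\beta_x}$ does not depend on $x$.

Let $\beta$ have type $(d_1,d_2,d_3)$. Write $\beta=\beta_0$ with $d=d_1$ and $\alpha$ of type $(d_2,d_3)$. For primitive $x$ the class $\beta_x$ is primitive, so we may assume $d_1=1$. Next, write $\beta=\beta_0$ with $d=d_2$ and $\alpha=e_1\wedge e_2+d_3e_3\wedge e_4$. For $x=e_3$ the class $\alpha\wedge x$ is primitive, so $\beta_x$ has type $(1,1,d_2d_3)$. Therefore $F_\beta=0$.
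\end{proof}

\section{The formula in arbitrary rank}\label{sec-higher}

Until Section \ref{sec-proof}, $v$ is primitive and positive, with $r>0$. The class $H=b^\#$ is then ample. By \eqref{eq-adj}, $b$ is a multiple of $H^2$. So $v$ remains a Hodge class in any family in which $H$ and $D$ do.

\subsection{Line bundles along the Hodge locus}

\begin{lem}\label{lem-cone}
There is a non-empty open cone $\Omega\subset H^2(A,\RR)$ with the following property. For every integral class $B\in\Omega$, there is a connected algebraic family of $H$-polarized abelian threefolds through $A$ in which $D$ remains a Hodge class and $B$ is a Hodge class on some fibre.
\end{lem}

\begin{proof}
Diagonalize the Hermitian form of $D$ with respect to that of $H$. This splits $H_1(A,\RR)$ into three complex lines. Varying the complex structure on each line gives a family over the cube $\mathfrak h^3$ of the upper half-plane, along which $H$ and $D$ stay of type $(1,1)$. The family maps to a connected component of the relative N\'eron--Severi scheme over a moduli space of polarized abelian threefolds with level structure, and this component is algebraic.

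The real $(1,1)$-classes form a vector bundle over $\mathfrak h^3$. Its total space has real dimension $15$ and maps to $H^2(A,\RR)$. It suffices to show that this map is a submersion at some point. Consider $i\sum b_{jk}\,dz_j\wedge d\bar z_k$ with $(b_{jk})$ Hermitian, and a tangent vector $(\mu_1,\mu_2,\mu_3)$ to $\mathfrak h^3$. Up to a constant, the first order variation of the $(0,2)$-part has coordinates $b_{jk}\mu_j-b_{kj}\mu_k$ for $j<k$. The determinant of this linear map is $\pm(b_{12}b_{23}b_{31}-b_{21}b_{32}b_{13})$, which is non-zero for a general Hermitian matrix.
\end{proof}

For $B\in H^2(A,\ZZ)$, set $f(B)=\int ve^B$ and $g(B)=\Pf\big(\ch_2(ve^B)\big)$.

\begin{lem}\label{lem-coprime}
There are an integral class $B_0\in\Omega$ and $t\in\ZZ$ such that $f(B_0+tH)$ is non-zero and coprime to $g(B_0+tH)$.
\end{lem}

\begin{proof}
As polynomials in $t$, $f$ and $g$ have degrees $3$ and $6$, with leading coefficients independent of $B_0$. The leading coefficient of $f$ is $r\Pf(H)$. Their resultant $\mathrm{Res}(B_0)$ is a polynomial in $B_0$.

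We first show that it is not identically zero. Take $B_0=-D/r$ and write $P=\Pf(b)$. By \eqref{eq-adj},
\[r^2f=r^3P^2t^3-3rPt+N,\qquad r\,\ch_2(ve^{B_0+tH})=(r^2Pt^2-1)\,b.\]
So $g$ is proportional to $(f')^3$. Moreover $f$ has simple roots, because $N^2\neq4P$.

The polynomial $f(B)$ has degree at most one in each of the $15$ coordinates of $B$. Up to sign, its coefficients are the coordinates of $v$. As $v$ is primitive, $f$ is a non-zero function modulo every prime. So there is a class modulo $M=6r\Pf(H)$ on which $f$ is coprime to $M$. The points of $\Omega$ in this class are Zariski dense, and we choose $B_0$ among them with $\mathrm{Res}(B_0)\neq0$.

A prime dividing both $f(B_0+tH)$ and $g(B_0+tH)$ divides $\mathrm{Res}(B_0)$. Let $p$ be a prime factor of this integer. If $p|M$, we require $p|t$. Otherwise $p\geq5$ and $f$ is a non-zero cubic in $t$ modulo $p$, and we require $t$ not to be a root. Any large $t$ satisfying these congruences works.
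\end{proof}

\subsection{Reduction to rank one}

\begin{theo}\label{theo-reduction}
A primitive positive class can be transformed into a class $(1,0,-\beta,-n)$, with $\beta$ positive, by derived equivalences as in {\rm(R1)} and {\rm(R2)} and deformations as in Proposition \ref{prop-defo}.
\end{theo}

\begin{proof}
We may assume $r>0$.

\emph{Step 1: making $r$ coprime to $\Pf(D)$.} Choose $B=B_0+tH$ as in Lemma \ref{lem-coprime}. By Lemma \ref{lem-cone}, we can deform $(A,v)$ until $B$ is the class of a line bundle. Twist by this bundle, apply $\Phi$, and shift if necessary. The new class has rank $|f(B)|>0$, and the Pfaffian of its first Chern class is $\pm g(B)$. We rename it $v$, so that $\gcd(r,\Pf(D))=1$.

\emph{Step 2: making $v$ a polynomial in $H$.} We have $b\equiv D^2/2\pmod r$. By \eqref{eq-adj}, it follows that $H=b^\#\equiv\Pf(D)D\pmod r$. Let $\lambda\in\ZZ$ be an inverse of $\Pf(D)$ modulo $r$. Then $(\lambda H-D)/r$ is an integral Hodge class. Twisting by the corresponding line bundle does not change $b$, and replaces $D$ by $\lambda H$. Now $v\in\QQ[H]$.

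\emph{Step 3: specializing to a product.} Deform $(A,H)$ to a product $E_1\times E_2\times E_3$ with a product polarization. Then $v$ is a primitive element of
\[\bigotimes_iH^{2*}(E_i,\ZZ)=\ZZ^2\otimes\ZZ^2\otimes\ZZ^2,\]
and autoequivalences of the factors act through $\mathrm{SL}_2(\ZZ)^3$. We have $v=\re(\lambda'e^{Z})$, where $Z$ is diagonal with entries in the upper half-plane. The group acts on these entries by M\"obius transformations, so positivity is preserved.

\emph{Step 4: reducing the cube.} We follow \cite{Bh}. View $v$ as a $2\times2\times2$ cube of integers with the rank at one corner. Choose an element of the orbit whose rank $r$ is positive and minimal. By the Euclidean algorithm, $r$ divides the three adjacent entries, and we clear them by twisting. We obtain $(r,0,-\beta,-n)$ with $\beta=(\beta_1,\beta_2,\beta_3)$.

Add to a face containing the corner the opposite face. The rank is unchanged, and two entries of $-\beta$ become adjacent to it. By minimality, $r$ divides every $\beta_i$. The same operation turns one entry $-\beta_i$ into $-\beta_i-n$. Clearing the adjacent entries again does not change the cube modulo $r$, so the previous argument gives $r\,|\,\beta_i+n$. Hence $r$ divides $v$, and $r=1$. The class $\beta$ is positive by Lemma \ref{lem-positive}.
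\end{proof}

\subsection{Proof of the formula}\label{sec-proof}

\begin{theo}\label{theo-main}
Let $v$ be a primitive Chern character on an abelian threefold, with $\Delta=\Delta(v)>0$. If $v$ is not positive, then $\DT(v)=0$. If $v$ is positive, then
\[\DT(v)=\sum_{(k,\delta)\in\cD(v)}(-1)^{\Delta-\Delta/k^2}\,\frac{\delta^2}k\;c\Big(\frac\Delta{k^2}\Big).\]
In particular, $\DT(v)=c(\Delta)$ when $v$ is positive and $v^\flat$ is primitive.
\end{theo}

\begin{proof}
We may assume $r>0$. Then $\Pf(b)>0$ by \eqref{eq-disc}.

Suppose that $v$ is not positive. By Lemma \ref{lem-positive}, the Hermitian form of $b$ has a negative eigenvalue with respect to any polarization. The corresponding spectral projector defines a nef class in $\NS(A)_\RR$ which pairs negatively with $b$. So there is an ample class $H'$ with $H'\cdot b<0$. By the Bogomolov inequality there is no $H'$-semistable sheaf of class $v$, and $\DT(v)=0$ by (R1).

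Suppose that $v$ is positive. The operations of Theorem \ref{theo-reduction} preserve $\DT$. They act on integral cohomology by isomorphisms which preserve $\chi$, $\Delta$ and the set of pure classes. So they also preserve $\cD(v)$, and we may assume $v=(1,0,-\beta,-n)$ with $\beta$ positive. Differentiating \eqref{eq-disc} gives
\[\Delta=4\Pf(\beta)-n^2,\qquad v^\flat=\big(n,\ 2\beta^\#,\ n\beta,\ n^2-2\Pf(\beta)\big).\]

Let us describe $\cD(v)$. A pure class of non-zero rank $r'$ has the form $r'e^{D'/r'}$. Hence $v$ is congruent to an integral pure class modulo $\delta$ if and only if $\delta$ divides $\beta$ and $n$.

The rank component of the congruence $v^\flat\equiv jv$ says $j\equiv n\pmod{2k\delta}$. As $k|j$, this forces $k|n$, and then $j^2\equiv n^2\pmod{4k^2\delta}$. The remaining conditions say that $k^2\delta|\Pf(\beta)$ and that $k\delta$ divides
\[\tfrac12(v^\flat-nv)=\big(0,\ \beta^\#,\ n\beta,\ n^2-\Pf(\beta)\big).\]
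The divisibility of the last two entries follows from the other conditions. So $(k,\delta)\in\cD(v)$ if and only if $k|n$ and \eqref{eq-n} holds.

Since $\Delta\equiv n$ and $\Delta/k^2\equiv n/k$ modulo $2$, the formula is Theorem \ref{theo-rank-one}. For the last statement, note that $(1,1)\in\cD(v)$ and that $k$ divides $v^\flat$ for every $(k,\delta)\in\cD(v)$.
\end{proof}

\section{Explicit computations}\label{sec-explicit}

\subsection{Non-vanishing}

\begin{prop}\label{prop-nonvanishing}
If $v$ is primitive and positive, then $\DT(v)\geq\frac12c(\Delta(v))>0$.
\end{prop}

\begin{proof}
The term $k=1$ is $c(\Delta)$. It is positive by \eqref{eq-c}, because $\Delta\equiv0,3\pmod4$. A term is negative only if $k$ is even and $\Delta/k^2$ is odd. In that case write $\Delta=4n$ and $\Delta/k^2=4n'-1$, so that $n\geq\frac34k^2n'$.

Let $\sum p(j)q^j=\prod(1-q^j)^{-6}$, and set $c_0(j)=c(4j)$. From \eqref{eq-c},
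\[c_0(n')=2\sum_{j\geq0}p(n'-j^2-j),\qquad c(4n'-1)=p(n')+2\sum_{j\geq1}p(n'-j^2)\leq\tfrac32c_0(n').\]
The series $\sum c_0(j)q^j$ is the product of $(1-q)^{-6}$ and a series with non-negative coefficients. So $c_0(j)/\binom{j+5}5$ is non-decreasing, and
\[\frac{c_0(n)}{c_0(n')}\geq\prod_{j=1}^5\frac{n+j}{n'+j}\geq\frac16\binom{3k^2/4+5}5 .\]
Divide the negative terms by $c(\Delta)$. Those with $k=2$ contribute at most $\frac52\cdot\frac32\cdot\frac6{56}<0.41$ in absolute value. For $k\geq4$ we have $\sum_{\delta|k}\delta^2/k<2k$, so they contribute at most $3k\cdot720\,(3k^2/4)^{-5}$. The sum of these bounds over even $k\geq4$ is less than $0.04$.
\end{proof}

\begin{theo}\label{theo-existence}
Every positive Chern character is the class of a $\sigma$-semistable object, for every $\sigma\in\Stab^\circ(A)$. If $r>0$, $b$ is positive and $N^2<4\Pf(b)$, then $v$ is the class of a Gieseker semistable sheaf for every polarization.
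\end{theo}

\begin{proof}
Write $v=mv_0$ with $v_0$ primitive. It is an integral Hodge class, hence a Chern character, since the integral Hodge conjecture holds for abelian threefolds \cite{Gr}. By Proposition \ref{prop-nonvanishing} and (R1), the invariants $\DT_\sigma(v_0)$ and $\DT_H(v_0)$ are non-zero. So there is a semistable object $E$ of class $v_0$, and we take $E^{\oplus m}$. The hypothesis of the second statement is positivity, by Lemma \ref{lem-positive}.
\end{proof}

\subsection{Examples}

Let $\vartheta$ be a principal polarization on $A$.

\begin{expl}
For $v=(r,0,-\vartheta^2/2,0)$ with $r\geq1$, we have $\Delta=4r$, and the last component of $v^\flat$ is $-2$. Hence $\cD(v)=\{(1,1)\}$ and
\[2+\sum_{r\geq1}\DT(r,0,-\vartheta^2/2,0)\,q^r=2\sum_{j\geq0}q^{j^2+j}\prod_{j\geq1}(1-q^j)^{-6}=2+12q+56q^2+208q^3+\cdots .\]
\end{expl}

\begin{expl}
The rank two class $v=(2,\vartheta,-\vartheta^2/2,0)$ has $b=3\vartheta^2/2$, $N=8$ and $\Delta=11$. So $\DT(v)=c(11)=152$.
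\end{expl}

\end{document}
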